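\documentclass[reqno]{amsart}
\usepackage{mathtools,amssymb}
\usepackage[mathscr]{eucal}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dom}{Dom}
\DeclareMathOperator{\Id}{Id}
\DeclarePairedDelimiter\IP{\langle}{\rangle}
\DeclarePairedDelimiter\norm{\lVert}{\rVert}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Dd}{\mathscr{D}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\dd}{\mathop{}\!{\mathrm d}}
\newcommand{\ii}{\mathrm i}
\newcommand{\ee}{\mathrm e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\usepackage[colorlinks=true,linkcolor=red,citecolor=black]{hyperref}

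\title{P\'olya's conjecture for solids with round sections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove P\'olya's conjecture for the Dirichlet Laplacian on every open set of finite measure in $\R^d$, $d\geq3$, whose sections by a family of parallel hyperplanes are balls. The radii and centers of these balls are arbitrary. In particular, the conjecture holds for all convex solids of revolution in every dimension and for all ellipsoids in $\R^3$. The proof compares the Laplacian with a one-dimensional Dirac operator with a matrix weight, whose flux gives the Weyl term. The comparison rests on a new inequality for the operator $(k^2+\Delta)_+^{1/2}$ on a ball, which we obtain by counting the zeros of solutions to a Wiener--Hopf equation on an interval.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Motivation and background}

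Semi-classical analysis predicts the number of quantum states below a given energy from a volume in phase space. A basic question in spectral theory asks when this prediction is not only asymptotically correct, but is a bound at every energy. For the Laplacian on a Euclidean domain this is P\'olya's conjecture.

In this paper we prove the Dirichlet conjecture in all dimensions $d\geq3$ for a class of domains described by $d$ arbitrary functions of one variable. In general these domains do not tile space, are not products, and do not allow separation of variables. We first recall the conjecture and what is known about it, and then state our results.

\subsubsection{Weyl's law and P\'olya's conjecture}

Let $\Omega\subset\R^d$ be a nonempty open set of finite measure. The Dirichlet Laplacian $-\Delta^\Omega$ is the self-adjoint operator in $L^2(\Omega)$ defined by the form $\int_\Omega|\nabla u|^2$ on $H^1_0(\Omega)$. Its spectrum consists of eigenvalues $\lambda_1\leq\lambda_2\leq\cdots$. For a self-adjoint operator $T$ we write
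\[
 N(T,\lambda)=\tr\mathbf 1_{(-\infty,\lambda)}(T),\qquad
 N(T,\lambda_+)=\tr\mathbf 1_{(-\infty,\lambda]}(T).
\]
Weyl's law states that $N(-\Delta^\Omega,\lambda)\sim L_d|\Omega|\lambda^{d/2}$ as $\lambda\to\infty$, where
\[
 L_d\coloneqq(2\pi)^{-d}\,|\{\xi\in\R^d:|\xi|<1\}|.
\]
P\'olya's conjecture, which goes back to 1954~\cite{P54}, is the inequality
\begin{equation}\label{eq:polya}
 N(-\Delta^\Omega,\lambda_+)\leq L_d|\Omega|\lambda^{d/2}\qquad(\lambda>0).
\end{equation}
P\'olya proved it for tiling domains~\cite{P61}. The inequalities of Berezin~\cite{Be} and of Li and Yau~\cite{LY} imply~\eqref{eq:polya} for all $\Omega$ with an extra factor $(1+2/d)^{d/2}$.

\subsubsection{Domains that do not tile}

Filonov, Levitin, Polterovich and Sher proved~\eqref{eq:polya} for balls in all dimensions~\cite{FLPS} and for planar annuli~\cite{FLPS2}, and Li treated spherical shells~\cite{Li}. These proofs separate variables and count lattice points. For the disc, Baur~\cite{Ba} found an exact formula for the remainder. Very recently, Tang and Wang~\cite{TW} proved the conjecture for all bounded, simply connected domains in the plane.

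In dimensions $d\geq3$, the other results that we know of use a product structure, a small parameter, or a domain for which the inequality is already available. Laptev~\cite{La} showed that~\eqref{eq:polya} passes from a set of dimension at least two to its products with arbitrary sets. He and Wang~\cite{HW} treated thin products, and Jiang and Lin~\cite{JL} obtained examples by removing pieces from suitable domains. Closest in geometry to our work is the result of Freitas and Salavessa~\cite{FS} on sufficiently narrow sectors of certain domains of revolution with analytic boundary. To our knowledge, the conjecture has been open even for spheroids in $\R^3$.

\subsubsection{Counting eigenvalues by a flux}

Our starting point is the work of Fournais, Frank, Goffeng, Kachmar and Sundqvist~\cite{FFGKS} on the Pauli operator in a planar domain. They bound the number of its negative eigenvalues from below in terms of the magnetic flux, with the semi-classical constant, by passing to a twisted Dirac operator $-\ii\partial_s+V$ on the boundary. Nothing is lost in the constant because the spectrum of that operator is an arithmetic progression, whose position is determined by $\int V$. The proof in~\cite{TW} also uses a first order equation along the boundary, now with operator coefficients, and the area enters through a trace.

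Both arguments use complex analysis, and both need the boundary to be a curve.

\subsubsection{Our aims}

We show that an exact count of this kind is also possible in higher dimensions. We place the Dirac operator on a line that runs through the domain. The sections orthogonal to this line are encoded in a matrix weight, and the trace of the weight is bounded by a fixed multiple of the volume of the section. Its integral then gives precisely the Weyl term. In this way~\eqref{eq:polya} is reduced to an inequality on each single section, regardless of how the sections vary along the line. We then prove that inequality for balls.

\subsection{The main result}

From now on $d\geq3$ and $n=d-1$. We write the points of $\R^d$ as $(t,x)\in\R\times\R^n$ and denote the sections of $\Omega$ by
\[
 \Omega_t\coloneqq\{x\in\R^n:(t,x)\in\Omega\}.
\]

\begin{theorem}\label{thm:main}
Let $d\geq3$ and let $\Omega\subset\R^d$ be a nonempty open set of finite measure. Assume that, after a rotation, $\Omega_t$ is a ball or is empty for almost every $t\in\R$. Then
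\begin{equation}\label{eq:main}
 N(-\Delta^\Omega,\lambda_+)<L_d|\Omega|\lambda^{d/2}\qquad\text{for all }\lambda>0.
\end{equation}
Equivalently, $\lambda_j>\bigl(j/(L_d|\Omega|)\bigr)^{2/d}$ for all $j\geq1$.
\end{theorem}

The set $\Omega$ need not be bounded, convex or smooth. Since the centers of the sections may move with $t$, it need not have any symmetry either. Oblique cones, corkscrews and dumbbells are all covered. We single out two classical families.

\begin{corollary}\label{cor:examples}
The inequality~\eqref{eq:main} holds for
\begin{enumerate}
\item every nonempty, bounded, convex open set in $\R^d$ that is invariant under all rotations about a line;
\item every ellipsoid in $\R^3$, and every ellipsoid in $\R^d$ whose semi-axes satisfy $r_1\geq r_2=\dots=r_{d-1}\geq r_d$.
\end{enumerate}
\end{corollary}

\begin{proof}
In the first case the nonempty sections orthogonal to the line are balls. In the second case the ellipsoid is $\{X\in\R^d:\sum_jc_jX_j^2<1\}$ with $c_j=r_j^{-2}$, and
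\[
 \sum_jc_jX_j^2=c_2|X|^2+l_+(X)\,l_-(X),\qquad
 l_\pm(X)\coloneqq\sqrt{c_d-c_2}\,X_d\pm\sqrt{c_2-c_1}\,X_1 .
\]
If $l_+=0$, the ellipsoid is a ball. Otherwise, on each level hyperplane of $l_+$ the quadratic form is $c_2|X|^2$ plus a linear function. The section by such a hyperplane is therefore a ball or is empty.
\end{proof}

\begin{remark}
Two standard arguments give further examples. If $\Omega$ is as in Theorem~\ref{thm:main} and contains $m$ disjoint congruent copies of an open set $\Omega'$ with $|\Omega'|=|\Omega|/m$, then~\eqref{eq:main} holds for $\Omega'$ by domain monotonicity. This applies to an octant of an ellipsoid in $\R^3$, and to the sectors of angle $2\pi/m$ of a convex solid of revolution, for every $m$. Moreover, by~\cite[Theorem~2.8]{La}, the inequality~\eqref{eq:polya} holds for the product of $\Omega$ with any bounded open set.
\end{remark}

\subsection{An inequality on the sections}

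For $k\geq0$, let $h_k=(k^2+\Delta)_+^{1/2}$ be the Fourier multiplier in $L^2(\R^n)$ with symbol $(k^2-|\xi|^2)_+^{1/2}$. For an open set $\omega\subset\R^n$ we introduce the quadratic form
\begin{equation}\label{eq:def-E}
 \E_k^\omega(u)\coloneqq\int_\omega\bigl(|\nabla u|^2-k^2|u|^2+|h_ku|^2\bigr)\dd x
 \qquad(u\in H^1_0(\omega)).
\end{equation}
Here and below, functions in $H^1_0$ are extended by zero. We call the form \emph{positive} if $\E_k^\omega(u)>0$ for all $u\neq0$; this condition is void if $\omega$ is empty. Theorem~\ref{thm:main} follows at once from the next two results.

\begin{theorem}\label{thm:criterion}
Let $\Omega\subset\R^d$ be a nonempty open set of finite measure and let $k>0$. If $\E_k^{\Omega_t}$ is positive for almost every $t$, then~\eqref{eq:main} holds at $\lambda=k^2$.
\end{theorem}

\begin{theorem}\label{thm:ball}
Let $n\geq2$ and let $B\subset\R^n$ be a ball. Then $\E_k^B$ is positive for every $k\geq0$.
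\end{theorem}

Let $\tilde h_k$ be the multiplier with symbol $(|\xi|^2-k^2)_+^{1/2}$. By Plancherel's theorem, Theorem~\ref{thm:ball} says that
\begin{equation}\label{eq:leak}
 \int_{\R^n\setminus B}|h_ku|^2\dd x<\int_{\R^n}|\tilde h_ku|^2\dd x
 \qquad(0\neq u\in H^1_0(B)).
\end{equation}
In words, what the low frequencies of $u$ leak out of the ball is controlled by the high frequencies. It is essential for us that the constant is one.

\begin{remark}[The interval]
We were led to~\eqref{eq:leak} by the case of an interval in $\R$. There the two symbols $h_k(\xi)\mp\ii\sgn(\xi)\tilde h_k(\xi)$ are the boundary values of $\sqrt{k^2-\xi^2}$ from the upper and the lower half-plane, so their convolution kernels are supported on opposite half-lines. Hence $|h_ku|=|\sgn(-\ii\partial_x)\tilde h_ku|$ outside the interval, which gives the non-strict form of~\eqref{eq:leak}. The exterior of a ball in $\R^n$, $n\geq2$, is not a disjoint union of half-spaces, and we need a different argument.
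\end{remark}

\begin{remark}
We do not prove the conjecture for arbitrary domains, and we do not treat Neumann boundary conditions. We do not know whether $\E_k^\omega$ is positive for every bounded convex set $\omega\subset\R^n$. By Theorem~\ref{thm:criterion}, this would imply~\eqref{eq:main} for all convex bodies in $\R^{n+1}$.
\end{remark}

\subsection{Overview of the paper}

In Section~\ref{sec:Dirac} we compute the mean number of eigenvalues in $(-1,1)$ of a twisted Dirac operator with a matrix weight. In Section~\ref{sec:criterion} we compare the Laplacian with such an operator and prove Theorem~\ref{thm:criterion}.

The remaining sections contain the proof of Theorem~\ref{thm:ball}. In Section~\ref{sec:zero} we show that a failure of positivity would produce a zero mode, and we transform this zero mode into a solution of a Wiener--Hopf equation on an interval. The nature of the equation depends on the parity of $n$. For even $n$ it involves the Hilbert transform, and for odd $n$ it is of Volterra type. In Sections~\ref{sec:even} and~\ref{sec:odd} we show that in both cases there is only the trivial solution.

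We use the variational principle as it is formulated in Glazman's lemma~\cite[Theorem~1.25]{FLW}: if $T$ is self-adjoint and bounded from below, then $N(T,0)$ is the supremum of the dimensions of the subspaces of its form domain on which its quadratic form is negative definite. Inner products are linear in the first entry.

\section{Twisted Dirac operator with a matrix weight}\label{sec:Dirac}

Let $I=(t_0,t_1)$ be a bounded interval. Let $A$ be a bounded, measurable function on $I$ with values in the Hermitian $r\times r$ matrices, such that $A(t)\geq\varepsilon\Id$ for some $\varepsilon>0$. In analogy with~\cite[Section~4]{FFGKS}, we call
\[
 \Phi_A\coloneqq\frac1{2\pi}\int_I\tr A(t)\dd t
\]
its flux. We equip $L^2(I;\C^r)$ with the norm $\norm{v}_A^2=\int_I\IP{Av,v}\dd t$ and consider, for $\alpha\in[0,1)$, the operator
\[
 \Dd_\alpha=-\ii A^{-1}\partial_t,\qquad
 \dom(\Dd_\alpha)=\{v\in H^1(I;\C^r):v(t_1)=\ee^{2\pi\ii\alpha}v(t_0)\}.
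\]
On this domain $-\ii\partial_t$ is self-adjoint for the unweighted norm, and $A$ is bounded with bounded inverse. Hence $\Dd_\alpha$ is self-adjoint for the weighted norm. Its resolvent is compact.

The following proposition is a version of the classical monotonicity of eigenphases for first order systems; see~\cite[Chapter~10]{At}. Eigenphases whose total motion is given by a trace are also central in~\cite{TW}.

\begin{proposition}\label{prop:average}
It holds that
\[
 \int_0^1\tr\mathbf 1_{(-1,1)}(\Dd_\alpha)\dd\alpha=2\Phi_A .
\]
\end{proposition}

\begin{proof}
Let $W(t,z)$ be the matrix solution of
\[
 \partial_tW=\ii zA(t)W,\qquad W(t_0,z)=\Id .
\]
It is entire in $z$ and unitary for real $z$. For real $z$ we have $\partial_t(W^*\partial_zW)=\ii W^*AW$. The monodromy $U(z)\coloneqq W(t_1,z)$ therefore satisfies
\begin{equation}\label{eq:generator}
 -\ii U(z)^*U'(z)=\int_IW(t,z)^*A(t)W(t,z)\dd t .
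\end{equation}
This matrix is positive definite and has trace $2\pi\Phi_A$.

By Rellich's theorem for analytic families of normal matrices~\cite[Chapter~II, Theorem~1.10 and \S6.2]{Ka}, there are real functions $\theta_1,\dots,\theta_r$ and an orthonormal basis $f_1,\dots,f_r$, all real analytic in $z\in\R$, such that $Uf_j=\ee^{2\pi\ii\theta_j}f_j$. Differentiation gives $2\pi\theta_j'=\IP{-\ii U^*U'f_j,f_j}$. By~\eqref{eq:generator},
\[
 \theta_j'>0\qquad\text{and}\qquad\sum_{j=1}^r\theta_j'=\Phi_A .
\]
The multiplicity of $z$ as an eigenvalue of $\Dd_\alpha$ equals the dimension of the kernel of $U(z)-\ee^{2\pi\ii\alpha}$, that is, the number of indices $j$ with $\theta_j(z)\in\alpha+\Z$. Consequently,
\[
 \tr\mathbf 1_{(-1,1)}(\Dd_\alpha)=\sum_{j=1}^r\#\Bigl((\alpha+\Z)\cap\bigl(\theta_j(-1),\theta_j(1)\bigr)\Bigr).
\]
The integral of the right hand side over $\alpha$ is $\sum_j(\theta_j(1)-\theta_j(-1))=2\Phi_A$.
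\end{proof}

\begin{corollary}\label{cor:Dirac}
Let $\mathcal M$ be a subspace of $H^1_0(I;\C^r)$ such that
\[
 \int_I\IP{A^{-1}v',v'}\dd t<\int_I\IP{Av,v}\dd t\qquad(0\neq v\in\mathcal M).
\]
Then $\dim\mathcal M\leq2\Phi_A$.
\end{corollary}

\begin{proof}
For every $\alpha$ we have $\mathcal M\subset\dom(\Dd_\alpha)$, and the assumption says that $\norm{\Dd_\alpha v}_A<\norm{v}_A$. Glazman's lemma for $\Dd_\alpha^2-1$ yields $\dim\mathcal M\leq\tr\mathbf 1_{(-1,1)}(\Dd_\alpha)$. We integrate over $\alpha$ and apply Proposition~\ref{prop:average}.
\end{proof}

\section{Proof of Theorem~\ref{thm:criterion} using the Dirac operator}\label{sec:criterion}

We fix $k>0$ and write $h=h_k$. On functions of $(t,x)$, this operator acts in the variable $x$.

Let $(e_j)_{j\geq1}$ be an orthonormal basis of the space of functions in $L^2(\R^n)$ whose Fourier transform vanishes for $|\xi|>k$, and put $\phi_j\coloneqq h^{1/2}e_j$. Each $\phi_j$ is real analytic and not identically zero, and
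\begin{equation}\label{eq:h-sum}
 h=\sum_{j\geq1}\IP{\cdot,\phi_j}\phi_j
\end{equation}
in the strong operator topology. The Weyl constant enters through the following identity.

\begin{lemma}\label{lem:density}
For every $x\in\R^n$ we have $\sum_{j\geq1}|\phi_j(x)|^2=\pi L_dk^d$.
\end{lemma}

\begin{proof}
With the unitary normalization of the Fourier transform, $\phi_j(x)$ is the inner product of $\hat e_j$ with $(2\pi)^{-n/2}(k^2-|\xi|^2)_+^{1/4}\ee^{-\ii x\cdot\xi}$. By Parseval's identity, the sum equals
\[
 (2\pi)^{-n}\int_{\R^n}(k^2-|\xi|^2)_+^{1/2}\dd\xi .
\]
The integral is half the volume of a ball of radius $k$ in $\R^{n+1}$, that is, $\frac12(2\pi)^dL_dk^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:criterion}]
Let $N$ be the number of eigenvalues of $-\Delta^\Omega$ in $(0,k^2]$, and let $\mathcal M_0$ be the span of the corresponding eigenfunctions. We may assume that $N\geq1$.

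\textbf{Step 1.} (Removing the derivatives along the sections.)

If $u\in H^1_0(\Omega)$, then $u(t,\cdot)\in H^1_0(\Omega_t)$ for almost every $t$. Indeed, a sequence in $C_c^\infty(\Omega)$ that converges to $u$ has a subsequence whose sections converge in $H^1(\R^n)$ for almost every $t$. For $0\neq u\in\mathcal M_0$ the hypothesis therefore gives
\[
 \int_\Omega\bigl(|\partial_tu|^2-|hu|^2\bigr)
 =\int_\Omega\bigl(|\nabla_{t,x}u|^2-k^2|u|^2\bigr)-\int_\R\E_k^{\Omega_t}\bigl(u(t,\cdot)\bigr)\dd t<0 .
\]
The form on the left is continuous on $H^1_0(\Omega)$. By approximating a basis of $\mathcal M_0$, we find a subspace $\mathcal M_1\subset C_c^\infty(\Omega)$ of dimension $N$ on which it is still negative definite.

For $r\geq1$ we define $S\colon\C^r\to L^2(\R^n)$ by $Sc=\sum_{j\leq r}c_j\phi_j$. We have $0\leq SS^*\leq h\leq k$. By~\eqref{eq:h-sum} and dominated convergence, $SS^*u\to hu$ in $L^2(\R^d)$ as $r\to\infty$. Since $\mathcal M_1$ has finite dimension, we can fix $r$ such that
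\begin{equation}\label{eq:finite-rank}
 \int_\Omega|\partial_tu|^2<\int_\Omega|SS^*u|^2\qquad(0\neq u\in\mathcal M_1).
\end{equation}

\textbf{Step 2.} (The matrix weight.)

Let $I$ be a bounded open interval such that all functions in $\mathcal M_1$ are supported in $I\times\R^n$. For $\varepsilon>0$ and $u\in\mathcal M_1$ we set
\[
 A(t)\coloneqq S^*\mathbf 1_{\Omega_t}S+\varepsilon\Id,\qquad v(t)\coloneqq S^*u(t,\cdot).
\]
The weight $A$ is measurable by Fubini's theorem and satisfies $\varepsilon\leq A\leq k+\varepsilon$. Moreover, $v\in C_c^\infty(I;\C^r)$ and
\begin{equation}\label{eq:potential}
 \IP{A(t)v(t),v(t)}\geq\int_{\Omega_t}|SS^*u|^2\dd x .
\end{equation}
The function $\partial_tu(t,\cdot)$ vanishes outside $\Omega_t$. Hence, for every $c\in\C^r$,
\[
 |\IP{v'(t),c}|^2=\Bigl|\int_{\Omega_t}\partial_tu\;\overline{Sc}\dd x\Bigr|^2
 \leq\IP{A(t)c,c}\int_{\Omega_t}|\partial_tu|^2\dd x .
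\]
The choice $c=A(t)^{-1}v'(t)$ gives
\begin{equation}\label{eq:kinetic}
 \IP{A(t)^{-1}v'(t),v'(t)}\leq\int_{\Omega_t}|\partial_tu|^2\dd x .
\end{equation}

\textbf{Step 3.} (Counting.)

By~\eqref{eq:finite-rank}, \eqref{eq:potential} and~\eqref{eq:kinetic}, the function $v$ satisfies the strict inequality in Corollary~\ref{cor:Dirac} whenever $u\neq0$. In particular, the linear map $u\mapsto v$ is injective on $\mathcal M_1$, and we obtain
\[
 N\leq2\Phi_A\leq\frac1\pi\sum_{j=1}^r\int_\Omega|\phi_j(x)|^2\dd t\dd x+\frac{\varepsilon r|I|}{\pi}.
\]
We let $\varepsilon\to0$ and apply Lemma~\ref{lem:density}, to find
\[
 N\leq L_d|\Omega|k^d-\frac1\pi\int_\Omega|\phi_{r+1}(x)|^2\dd t\dd x .
\]
The last integral is positive, because the real analytic function $\phi_{r+1}$ cannot vanish on a nonempty open set.
\end{proof}

\begin{remark}
The weight $A$ is never differentiated, which is why no regularity of $t\mapsto\Omega_t$ is needed. As in~\cite{TW}, the inequality is strict because only finitely many terms of an infinite trace are used.
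\end{remark}

\section{Zero modes on the ball}\label{sec:zero}

We turn to Theorem~\ref{thm:ball}. By translation and scaling we may assume that $B$ is the unit ball in $\R^n$, $n\geq2$. In this section $\IP{\cdot,\cdot}$ is the inner product of $L^2(\R^n)$.

\subsection{A continuity argument}

We say that $0\neq u\in H^1_0(B)$ is a \emph{zero mode} at $k$ if
\begin{equation}\label{eq:zero-mode}
 \IP{\nabla u,\nabla\tilde u}-k^2\IP{u,\tilde u}+\IP{\mathbf 1_Bh_ku,h_k\tilde u}=0
 \qquad(\tilde u\in H^1_0(B)).
\end{equation}

\begin{lemma}\label{lem:continuity}
If Theorem~\ref{thm:ball} fails in dimension $n$, then for some $k>0$ there is a zero mode of the form
\begin{equation}\label{eq:sector}
 u(x)=f(|x|)\,Y(x),
\end{equation}
where $f$ is real and $Y$ is a real, homogeneous, harmonic polynomial.
\end{lemma}

\begin{proof}
We equip $H^1_0(B)$ with the norm $\norm{\nabla u}$. Then $\E_k^B$ is the form of an operator $\Id+K_k$, where $K_k$ is self-adjoint and $K_0=0$. The operator $K_k$ is compact since $H^1_0(B)$ embeds compactly in $L^2(B)$, and it is norm continuous in $k$ since $\norm{h_k-h_{k'}}\leq|k^2-k'^2|^{1/2}$. Thus the bottom of the spectrum of $\Id+K_k$ is a continuous function of $k$, equal to one at $k=0$. If the theorem fails, this function vanishes at some $k>0$. By compactness of $K_k$, zero is then an eigenvalue, and we have a zero mode.

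Consider the orthogonal projections of $L^2(\R^n)$ onto the spaces of functions $f(|x|)Y(x)$, where $Y$ runs through a real orthonormal basis of spherical harmonics. They commute with the Fourier transform and with multiplication by radial functions. Hence they commute with $\Delta$, $h_k$ and $\mathbf 1_B$, and they preserve $H^1_0(B)$. So they preserve the space of solutions of~\eqref{eq:zero-mode}, and so does complex conjugation. The lemma follows.
\end{proof}

\subsection{Reduction to a Wiener--Hopf equation}

Let $\ell$ be the degree of $Y$ in~\eqref{eq:sector}, and put
\[
 \mu\coloneqq\ell+\frac n2-1\geq0 .
\]
This number is an integer if $n$ is even and a half-integer if $n$ is odd. With principal branches of the powers, we define
\begin{equation}\label{eq:symbol}
 \sigma(\eta)\coloneqq\sgn(\eta)\,(-\ii\eta)^\mu\,(\ii\eta+k)\,(\ii\eta+2k)^\mu\qquad(\eta\in\R).
\end{equation}
We denote the corresponding Fourier multiplier on the line by $\sigma(-\ii\partial_s)$.

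\begin{proposition}\label{prop:WH}
Assume that there is a zero mode of the form~\eqref{eq:sector} at some $k>0$. Then there is a real function $0\neq g\in H^{\mu+1/2}(\R)$, supported in $[-1,1]$, such that
\begin{equation}\label{eq:WH}
 \sigma(-\ii\partial_s)g=0\qquad\text{in }(-1,1)
\end{equation}
in the sense of distributions.
\end{proposition}

The idea is to use $y=\sqrt{k^2-|\xi|^2}$ as the Fourier variable. The functions $u$ and $\mathbf 1_Bh_ku$ then become the odd and the even part of a single entire function. We rely on the Paley--Wiener--Schwartz theorem~\cite[Theorem~7.3.1]{Ho}: an entire function is the Fourier transform of a distribution supported in $\{|x|\leq R\}$ if, and only if, it is bounded by $C(1+|\zeta|)^M\ee^{R|\im\zeta|}$ for some $C$ and $M$. We also note that, for $\rho,y\in\C$,
\begin{equation}\label{eq:type}
 \rho^2+y^2=k^2\quad\Longrightarrow\quad\bigl||\im\rho|-|\re y|\bigr|\leq k .
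\end{equation}
Indeed, $(\rho+\ii y)(\rho-\ii y)=k^2$, so one of the two factors has modulus at most $k$.

\begin{proof}[Proof of Proposition~\ref{prop:WH}]
We write $h=h_k$ and $\chi\coloneqq\mathbf 1_Bhu$. The function $\chi$ is real and has the form~\eqref{eq:sector} with the same $Y$. By~\eqref{eq:zero-mode} and the definition of $\chi$,
\begin{equation}\label{eq:system}
 \IP{\nabla u,\nabla\tilde u}-k^2\IP{u,\tilde u}+\IP{\chi,h\tilde u}+\IP{hu,\tilde\chi}-\IP{\chi,\tilde\chi}=0
 \qquad(\tilde u,\tilde\chi\in C_c^\infty(B)).
\end{equation}

\textbf{Step 1.} (The function $g$.)

By the Bochner--Hecke formula~\cite[Chapter~IV, Theorem~3.10]{SW},
\[
 \hat u(\xi)=(-\ii)^\ell\,Y(\xi)\,a(|\xi|^2),\qquad
 a(\rho^2)=\int_0^1f(r)\,\frac{J_\mu(r\rho)}{(r\rho)^\mu}\,r^{2\mu+1}\dd r .
\]
In the same way, $\hat\chi(\xi)=(-\ii)^\ell Y(\xi)\,b(|\xi|^2)$. The function $z^{-\mu}J_\mu(z)$ is even, entire and bounded by $C\ee^{|\im z|}$. Hence $a$ and $b$ are entire, real on the real axis, and
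\[
 |a(\rho^2)|+|b(\rho^2)|\leq C\ee^{|\im\rho|}\qquad(\rho\in\C).
\]
Since $u\in H^1(\R^n)$ and $\chi\in L^2(\R^n)$, we also have
\begin{equation}\label{eq:L2}
 \int_0^\infty\bigl(\rho^2a(\rho^2)^2+b(\rho^2)^2\bigr)\rho^{2\mu+1}\dd\rho<\infty .
\end{equation}
We introduce the entire function
\begin{equation}\label{eq:def-q}
 q(y)\coloneqq b(k^2-y^2)-y\,a(k^2-y^2).
\end{equation}
It is real on the real axis, and its odd part is not zero since $u\neq0$. By~\eqref{eq:type}, $|q(y)|\leq C(1+|y|)\ee^{|\re y|}$. Therefore
\[
 q(y)=\int\ee^{-ys}\gamma(s)\dd s
\]
for a real distribution $\gamma\neq0$ supported in $[-1,1]$. For real $\eta$ and $\rho^2=k^2+\eta^2$ we have $|q(\ii\eta)|^2=b(\rho^2)^2+\eta^2a(\rho^2)^2$. So~\eqref{eq:L2} gives
\[
 \int_\R|q(\ii\eta)|^2(k^2+\eta^2)^\mu|\eta|\dd\eta<\infty,
\]
and $\gamma\in H^{\mu+1/2}(\R)$. We define $g(s)\coloneqq\ee^{-ks}\gamma(s)$. It remains to prove~\eqref{eq:WH}.

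\textbf{Step 2.} (Test functions.)

Let $\varphi\in C_c^\infty(\R)$ be real and supported in $[-R,R]$ with $R<1$, and put
\[
 \tilde q(y)\coloneqq\int\ee^{ys}\varphi(s)\dd s .
\]
For every $M$ this function is bounded by $C_M(1+|y|)^{-M}\ee^{R|\re y|}$. Splitting it into its even and odd parts, we write
\[
 \tilde q(y)=\tilde b(k^2-y^2)-y\,\tilde a(k^2-y^2).
\]
Here $\tilde a$ and $\tilde b$ are entire and real on the real axis, and $\tilde a(k^2-y^2)$ and $\tilde b(k^2-y^2)$ obey the same bounds as $\tilde q$.

If $\zeta\in\C^n$ and $\rho^2=\zeta\cdot\zeta$, then
\[
 2(\im\rho)^2=|\rho^2|-\re(\rho^2)\leq|\zeta|^2-\bigl(|\re\zeta|^2-|\im\zeta|^2\bigr)=2|\im\zeta|^2 .
\]
Together with~\eqref{eq:type}, this shows that the entire functions
\[
 (-\ii)^\ell\,Y(\zeta)\,\tilde a(\zeta\cdot\zeta)\qquad\text{and}\qquad(-\ii)^\ell\,Y(\zeta)\,\tilde b(\zeta\cdot\zeta)
\]
are bounded by $C(1+|\zeta|)^\ell\ee^{R|\im\zeta|}$. They also decay rapidly on $\R^n$. Hence they are the Fourier transforms of functions $\tilde u,\tilde\chi\in C_c^\infty(B)$. We insert these into~\eqref{eq:system} and use Plancherel's theorem and polar coordinates. With $a,b,\tilde a,\tilde b$ evaluated at $\rho^2$, the result is
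\begin{equation}\label{eq:radial}
 \int_0^\infty\Bigl[(\rho^2-k^2)\,a\tilde a+(k^2-\rho^2)_+^{1/2}\,(b\tilde a+a\tilde b)-b\tilde b\Bigr]\rho^{2\mu+1}\dd\rho=0 .
\end{equation}

\textbf{Step 3.} (A contour integral.)

We put $y=\sqrt{k^2-\rho^2}$ for $\rho\leq k$ and $y=\ii\sqrt{\rho^2-k^2}$ for $\rho\geq k$. As $\rho$ increases, $y$ follows the path $\mathcal C$ that runs from $k$ to $0$ and then up the imaginary axis. We have
\[
 q(y)\tilde q(y)=b\tilde b-y\,(b\tilde a+a\tilde b)+y^2a\tilde a .
\]
On both parts of the path, the bracket in~\eqref{eq:radial} therefore equals $-\re\bigl(q(y)\tilde q(y)\bigr)$. Since $\rho\dd\rho=-y\dd y$, we can rewrite~\eqref{eq:radial} as
\[
 \re\int_{\mathcal C}q(y)\,\tilde q(y)\,(k-y)^\mu(k+y)^\mu\,y\dd y=0 .
\]
Here the product of the two principal powers is nonnegative on $\mathcal C$ and equals $\rho^{2\mu}$.

The integrand is continuous in the half-strip $0\leq\re y\leq k$, $\im y\geq0$, holomorphic in its interior, and rapidly decreasing as $\im y\to\infty$. By Cauchy's theorem we may replace $\mathcal C$ by the half-line $y=k+\ii\eta$, $\eta\geq0$. This gives $\im\int_0^\infty F(\eta)\dd\eta=0$, where
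\[
 F(\eta)\coloneqq(-\ii\eta)^\mu(\ii\eta+k)(\ii\eta+2k)^\mu\,q(k+\ii\eta)\,\tilde q(k+\ii\eta).
\]
Because $F(-\eta)=\overline{F(\eta)}$, it follows that
\[
 \int_\R\sigma(\eta)\,q(k+\ii\eta)\,\tilde q(k+\ii\eta)\dd\eta=0 .
\]
Now $q(k+\ii\eta)=\int\ee^{-\ii\eta s}g(s)\dd s$ and $\tilde q(k+\ii\eta)=\int\ee^{\ii\eta s}\ee^{ks}\varphi(s)\dd s$. So the distribution $\sigma(-\ii\partial_s)g$ annihilates $\ee^{ks}\varphi$, which is an arbitrary real test function on $(-1,1)$.
\end{proof}

By Lemma~\ref{lem:continuity} and Proposition~\ref{prop:WH}, Theorem~\ref{thm:ball} follows once we show that no such function $g$ exists. What matters is that the numbers $0$, $k$ and $2k$ in~\eqref{eq:symbol} are real. This allows us to count zeros with Rolle's theorem, as is customary in the theory of total positivity~\cite{Kar}.

\section{Proof of Theorem~\ref{thm:ball} for even $n$ using the Hilbert transform}\label{sec:even}

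Let $\mathcal H$ be the Hilbert transform, that is, the multiplier with symbol $-\ii\sgn\eta$. Let $w(s)=(1-s^2)^{-1/2}$ for $|s|<1$ and $w(s)=0$ otherwise. We need the classical solution of the airfoil equation, in the following form.

\begin{lemma}\label{lem:airfoil}
Let $\mu\geq0$ be an integer, and let $\psi\in H^{-1/2}(\R)$ be real and supported in $[-1,1]$. If $\partial_s^\mu\mathcal H\psi=0$ in $(-1,1)$, then $\psi=Pw$ for a real polynomial $P$ of degree at most $\mu$.
\end{lemma}

\begin{proof}
In $(-1,1)$, the distribution $\mathcal H\psi$ is a real polynomial of degree less than $\mu$; it is zero if $\mu=0$. In the same interval we have $\mathcal Hw=0$ and $\mathcal H(T_jw)=-U_{j-1}$ for $j\geq1$, where $T_j$ and $U_j$ are the Chebyshev polynomials of degree $j$ of the first and second kind~\cite[22.13.3]{AS}. The functions $T_jw$ belong to $L^{3/2}(\R)\subset H^{-1/2}(\R)$, and $\int w\neq0$. Hence there is a real polynomial $P$ of degree at most $\mu$ such that $\psi-Pw$ has integral zero and $\mathcal H(\psi-Pw)=0$ in $(-1,1)$.

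It follows that $\psi-Pw=G'$, where $G\in H^{1/2}(\R)$ is supported in $[-1,1]$. The operator $\mathcal H\partial_s$ has symbol $|\eta|$, and $\mathcal H\partial_sG=0$ in $(-1,1)$. By dilation and mollification, $G$ is a limit in $H^{1/2}(\R)$ of functions in $C_c^\infty((-1,1))$. Testing the equation with these functions, we get $\int|\eta||\hat G(\eta)|^2\dd\eta=0$. Thus $G=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ball} for even $n$]
Suppose that the theorem fails, and let $g$ be given by Lemma~\ref{lem:continuity} and Proposition~\ref{prop:WH}. The number $\mu$ is an integer, and
\[
 \psi\coloneqq(\partial_s+k)(\partial_s+2k)^\mu g
\]
is a real element of $H^{-1/2}(\R)$ supported in $[-1,1]$. Equation~\eqref{eq:WH} says that $\partial_s^\mu\mathcal H\psi=0$ in $(-1,1)$. By Lemma~\ref{lem:airfoil}, $\psi=Pw$ with $\deg P\leq\mu$.

In particular, $\psi$ is integrable on $\R$ and smooth in $(-1,1)$. As a solution of an ordinary differential equation of order $\mu+1$ with this right hand side, $g$ belongs to $C^\mu(\R)$ and is smooth in $(-1,1)$. The functions
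\[
 g_j\coloneqq(\partial_s+2k)^jg\qquad(0\leq j\leq\mu)
\]
are therefore continuous on $\R$, and they vanish at $s=\pm1$.

We have $\partial_s+c=\ee^{-cs}\partial_s\ee^{cs}$ for real $c$. If $g_j$ has at least $j$ distinct zeros in $(-1,1)$, then it has at least $j+2$ in $[-1,1]$, and by Rolle's theorem $(\partial_s+c)g_j$ has at least $j+1$ distinct zeros in $(-1,1)$. By induction from $j=0$, the function $\psi=(\partial_s+k)g_\mu$ has at least $\mu+1$ distinct zeros in $(-1,1)$. Hence $P=0$. Then $g$ is a compactly supported solution of a homogeneous linear differential equation, so $g=0$. This is a contradiction.
\end{proof}

\section{Proof of Theorem~\ref{thm:ball} for odd $n$ using fractional integration}\label{sec:odd}

We first recall some facts on fractional derivatives; see~\cite[Chapter~I, \S5.5]{GS}. For $c\geq0$ and $\nu\in\R$, let $(\partial_s+c)^{-\nu}$ denote convolution with the distribution
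\[
 \ee^{-cs}\,\frac{s_+^{\nu-1}}{\Gamma(\nu)},
\]
which for $\nu\leq0$ is defined by analytic continuation. These operators act on the distributions supported in $[0,\infty)$. They preserve reality, commute with each other, and form a group in $\nu$ for fixed $c$. For $\nu\geq0$ the operator $(\partial_s+c)^\nu$ has the symbol $(\ii\eta+c)^\nu$. Finally, they are \emph{causal}: if two such distributions agree in $(-\infty,s_0)$, then so do their images.

\begin{proof}[Proof of Theorem~\ref{thm:ball} for odd $n$]
Suppose that the theorem fails, and let $g$ be given by Lemma~\ref{lem:continuity} and Proposition~\ref{prop:WH}. Now $\mu=m-\frac12$ with an integer $m\geq1$, and $g\in H^m(\R)$. We translate $g$ so that it is supported in $[0,2]$.

\textbf{Step 1.} (The left endpoint.)

Since $\ee^{\ii\pi\mu}=-\ee^{-\ii\pi\mu}$, we have $\sgn(\eta)(-\ii\eta)^\mu=\ee^{-\ii\pi\mu}(\ii\eta)^\mu$ for all real $\eta$. Thus~\eqref{eq:WH} says that the real distribution
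\[
 F\coloneqq\partial_s^\mu(\partial_s+k)\psi,\qquad\text{where}\quad\psi\coloneqq(\partial_s+2k)^\mu g,
\]
vanishes in $(0,2)$. It also vanishes in $(-\infty,0)$. Hence, in $(-\infty,2)$, it is a finite linear combination of derivatives of the Dirac mass $\delta$ at the origin. The symbol $\sigma$ has order $2m$, so $F\in H^{-m}(\R)$, and only derivatives of order less than $m$ can occur. Therefore $F=\sum_{j=0}^{m-1}c_j\partial_s^j\delta$ in $(-\infty,2)$, with real coefficients. We apply $\partial_s^{-\mu}$ and obtain, by causality,
\[
 (\partial_s+k)\psi=\sum_{j=0}^{m-1}c_j\,\frac{s_+^{\mu-j-1}}{\Gamma(\mu-j)}=s_+^{-1/2}P(s)\qquad\text{in }(-\infty,2),
\]
where $P$ is a real polynomial of degree at most $m-1$. In $(-\infty,2)$, the distribution $\psi$ is thus the bounded, continuous function that vanishes for $s\leq0$ and is given by
\[
 \psi(s)=\ee^{-ks}\int_0^s\ee^{k\varsigma}\varsigma^{-1/2}P(\varsigma)\dd\varsigma\qquad(0<s<2).
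\]
If $P=0$, then $g=(\partial_s+2k)^{-\mu}\psi$ vanishes in $(-\infty,2)$ by causality, and so $g=0$. Hence $P\neq0$. Since $\psi(0)=0$, Rolle's theorem applied to $\ee^{ks}\psi$ shows that $\psi$ has at most $m-1$ zeros in $(0,2)$.

\textbf{Step 2.} (The right endpoint.)

Let $0\leq j\leq m-1$. We have $(\partial_s+2k)^jg=(\partial_s+2k)^{j-\mu}\psi$, that is,
\[
 (\partial_s+2k)^jg(s)=\frac1{\Gamma(\mu-j)}\int_0^s\ee^{-2k(s-\varsigma)}(s-\varsigma)^{\mu-j-1}\psi(\varsigma)\dd\varsigma\qquad(0<s<2).
\]
The left hand side tends to zero as $s\to2$, because $g\in H^m(\R)\subset C^{m-1}(\R)$ vanishes for $s\geq2$. The right hand side is the convolution of an integrable function with a bounded one, so it is continuous up to $s=2$. The exponents $\mu-j-1$ run through $-\frac12,\frac12,\dots,m-\frac32$. We conclude that
\[
 \int_0^2\ee^{2k\varsigma}(2-\varsigma)^{-1/2}\,Q(\varsigma)\,\psi(\varsigma)\dd\varsigma=0
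\]
for every polynomial $Q$ of degree at most $m-1$.

By Step~1 we may take $Q(\varsigma)=\prod_i(\varsigma-s_i)$, where the $s_i$ are the points of $(0,2)$ at which $\psi$ changes sign. Then $Q\psi$ does not change sign in $(0,2)$ and has only finitely many zeros there, so the integral is not zero. This contradiction completes the proof of Theorem~\ref{thm:ball}, and with it the proof of Theorem~\ref{thm:main}.
\end{proof}

\end{document}
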